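# Almost polynomial subpacketization at the optimal caching rate, and denser Ruzsa–Szemerédi graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shangguan, Zhang and Ge asked how many packets per file are needed for coded caching with $K$ users at constant rate, and whether polynomially many suffice. Put $L(x)=(\log^*x)^{4\log^*x}$. We show that $K^{L(K)}$ packets suffice to come within any fixed $\varepsilon$ of the optimal Maddah-Ali–Niesen rate, at every memory ratio. Polynomially many packets suffice for a rate below any fixed iterated logarithm of $K$. The same construction gives, for every $c<1/4$, $n$-vertex graphs that decompose into $n^{\Omega(1/L(n))}$ induced matchings of size $cn$. The previous bound, $n^{\Omega(1/\log\log n)}$, dates from 2002.

## 1. Introduction

Logarithms are binary. We write $\log^{(j)}$ for the $j$-fold iterated logarithm, and $\log^*x$ for the least $j$ with $\log^{(j)}x\le1$. The function
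$$L(x)=(\log^*x)^{4\log^*x}$$
grows more slowly than $\log^{(j)}x$ for every fixed $j$.

A *placement delivery array* (PDA) [2] is an $F\times K$ array of stars and $S$ other symbols, with $Z$ stars in each column. Two cells holding the same non-star symbol must lie in different rows and columns, and the other two corners of their rectangle must be stars. A PDA gives a coded caching scheme for $K$ users with *memory ratio* $Z/F$, *rate* $S/F$ and *subpacketization* $F$.

### Previous results

At memory ratio $\mu$, the scheme of Maddah-Ali and Niesen [1] has rate tending to $(1-\mu)/\mu$. This is optimal for uncoded placement when there are at least $K$ files [3], and hence for PDAs. Its subpacketization is exponential in $K$.

Shangguan, Zhang and Ge [4] showed that a constant-rate PDA cannot have $F=O(K)$. They constructed constant-rate PDAs with $F=\exp(O(K^{1/t}))$ for each fixed $t$. They asked for the least possible $F$, and whether it is polynomial. Shanmugam, Tulino and Dimakis [5] obtained $F=K$ with rate $K^\delta$, for any fixed $\delta>0$. A recent table of constructions appears in [6].

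The strongest earlier bound at constant rate that we know comes from graph theory. An *$(r,t)$-Ruzsa–Szemerédi graph* is a graph whose edges can be partitioned into $t$ induced matchings of size $r$. Consider $n$ vertices and $r=cn$.

- Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld and Samorodnitsky [7] obtained $t=n^{\Omega(1/\log\log n)}$. Goel, Kapralov and Khanna [8] extended this to all $c<1/4$. It is still recorded as the best known bound in October 2026 [9].
- Fox, Huang and Sudakov [10] showed that $t=O(\log n)$ for $c\ge1/4$. For $c<1/4$ the known upper bounds have the form $n^{1-o(1)}$.

By Lemma 5 below, the graphs of [8] give PDAs with memory ratio $1/2+\varepsilon$, rate $1$ and $F=K^{O(\log\log K)}$.

### New results

**Theorem 1.** For every $0<\mu<1$, every $\varepsilon>0$ and all sufficiently large $K$, there is a PDA for $K$ users with memory ratio at most $\mu$, rate at most $(1-\mu)/\mu+\varepsilon$, and $F\le K^{L(K)}$.

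**Theorem 2.** For every integer $j\ge1$ there is a constant $C_j$ with the following property. For every $0<\mu<1$ and all sufficiently large $K$, there is a PDA for $K$ users with memory ratio at most $\mu$, rate at most $\log^{(j)}K$, and $F\le K^{C_j}$.

**Theorem 3.** For every $0<c<1/4$ and all sufficiently large $n$, there is a bipartite $(\lceil cn\rceil,t)$-Ruzsa–Szemerédi graph on $n$ vertices with $t=\lfloor n^{1/(2L(n))}\rfloor$.

We do not obtain constant rate and a constant exponent simultaneously, so the literal polynomial question of [4] remains open. Theorems 1 and 2 make either quantity constant while the other grows more slowly than any prescribed iterated logarithm. The results are asymptotic, and the thresholds are very large.

Theorems 1 and 3 follow from the next statement. It says that a small set can imitate $\mathbb Z_p^K$, with its coordinates and coordinate shifts, if a few coordinates may be erased.

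**Theorem 4.** Fix an integer $p\ge2$ and $\varepsilon>0$. For all sufficiently large $K$ there are

- a nonempty set $V$ with $p|V|\le K^{L(K)}$,
- maps $\chi_u:V\to\mathbb Z_p\cup\{*\}$ for $u\in[K]$, and
- injective partial maps $\pi_{u,j}:V\to V$ for $u\in[K]$ and $j\in\mathbb Z_p\setminus\{0\}$, each defined on at least $(1-\varepsilon)|V|$ points,

such that whenever $y=\pi_{u,j}(x)$:

1. $\chi_u(x)\ne*$ and $\chi_u(y)=\chi_u(x)+j$;
2. for every $v\ne u$, either $\chi_v(x)=\chi_v(y)$ or one of these two values is $*$.

### The idea

In [7, 8], a vertex is a vector of $d\approx\log K$ counters. User $u$ moves by adding its codeword, and level sets of an inner product separate its moves from those of other users. A move nearly preserves the vertex distribution only if the counters have range polynomial in $d$. This costs $\log d$ bits per symbol of the user's name, which explains the $\log\log K$.

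We keep the codes and level sets, but let many symbols share a counter as its digits, in the spirit of Behrend's construction [11]. Reading a digit then requires knowing the earlier symbols. This is enough, because two users need only be distinguished at the first position where their names differ.

Each position now needs its own test, and each test would ordinarily lose a constant fraction of the vertices. To avoid this loss, we reset the shared counters periodically. They then have no net drift, and their tests pass with probability close to $1$. Each reset is paid for by one move of a smaller construction of the same kind. The recursion has depth about $\log^*K$.

## 2. Matchings and PDAs

The following is a form of the correspondence in [4].

**Lemma 5.** Let $\mathcal F,\mathcal S$ be finite sets. Suppose that each of $K$ users $u$ has sets $A_u\subseteq\mathcal F$, $B_u\subseteq\mathcal S$ and a matching $\mathcal M_u\subseteq A_u\times B_u$ of size at least $(1-\mu)|\mathcal F|$. Suppose also that
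$$\mathcal M_u\cap(A_v\times B_v)=\varnothing\qquad(u\ne v).\tag{1}$$
Then the $\mathcal M_u$ are edge-disjoint induced matchings in their union. Moreover, there is a PDA with $F=|\mathcal F|$, $S\le|\mathcal S|$ and memory ratio at most $\mu$.

*Proof.* The first claim is immediate from (1). Trim all matchings to size $\lceil(1-\mu)|\mathcal F|\rceil$. Put $s$ in cell $(x,u)$ if $(x,s)\in\mathcal M_u$, and put stars elsewhere.

Suppose distinct cells $(x,u)$ and $(x',v)$ hold $s$. Then $u\ne v$, since $\mathcal M_u$ is a matching. As $s\in B_v$, condition (1) gives $x\notin A_v$. So cell $(x,v)$ is a star, and $x\ne x'$. By symmetry $(x',u)$ is a star. ∎

We also use a consequence of König's theorem.

**Rounding.** If a nonnegative matrix has all row and column sums at most $1$ and total sum $t$, then its support contains a matching of size at least $t$.

Indeed, every vertex cover of the support has at least $t$ vertices.

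## 3. Gadgets

Fix an integer $q\ge100$, and put
$$\eta=1/q,\qquad Q=q+1,\qquad \kappa=\frac{1+\eta}{1-\eta}.$$
On a finite set, the average $\operatorname{avg}$, the norm $\|\cdot\|_2$ and all densities refer to the uniform probability measure. For a word $u$, write $u_{<\ell}=(u_1,\dots,u_{\ell-1})$.

For $g:X\times[q]^n\to\mathbb R$, define
$$\Gamma_g(x,y;u,v)=\big(g(y,u)-g(x,u)\big)-\big(g(y,v)-g(x,v)\big).$$
Call $g$ a *potential* if $\operatorname{avg}g(\cdot,v)=0$ for every $v$, and put $\|g\|=\max_v\|g(\cdot,v)\|_2$. Any function can be *centered* to a potential by subtracting these averages. Centering does not change $\Gamma_g$.

**Definition.** A *gadget of length $n$* consists of a finite set $X$, nonnegative $X\times X$ matrices $J_u$ for $u\in[q]^n$, a *main potential* $f$, a finite family $H$ of *auxiliary potentials*, and subfamilies $H_1,\dots,H_n\subseteq H$. We require:

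- **(G1)** The row sums $a_u(x)$ and column sums $b_u(x)$ of $J_u$ are at most $1$.
- **(G2)** If $J_u(x,y)>0$ and $v_{<\ell}=u_{<\ell}$, then
$$\Gamma_f(x,y;u,v)+\sum_{h\in H_\ell}\Gamma_h(x,y;u,v)\ \ge\ \mathbf 1[u_\ell\ne v_\ell].\tag{2}$$

The *mass* of the gadget is $\min_u\operatorname{avg}a_u$. Its *imbalance* is $\max_u\|a_u-b_u\|_2$. Put
$$W_u(x,y)=\max_v\Gamma_f(x,y;u,v),$$
which is nonnegative because $v=u$ is allowed. We track four more parameters:
$$s=\log|X|,\qquad \phi=\|f\|,\qquad \sigma=\sum_{h\in H}\|h\|,\qquad \rho=\max_u\frac1{|X|}\sum_{x,y}J_u(x,y)W_u(x,y).$$

With $e_1,\dots,e_q$ the standard basis of $\mathbb Z^q$, let
$$\alpha(u)=\sum_{j=1}^nQ^{n-j}e_{u_j},\qquad \alpha_{<\ell}(u)=\sum_{j<\ell}Q^{n-j}e_{u_j}.$$
The vectors $\alpha(u)$ are distinct and nonnegative. They all have the same coordinate sum, which is less than $Q^n$.

### 3.1 The seed

**Lemma 6.** For all integers $n,T\ge1$ there is a gadget of length $n$, mass at least $1-\eta$ and imbalance at most $1/T$, with
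$$\sigma=0,\qquad \phi\le8q^2TQ^{3n},\qquad s=(q+1)\log(8q^2TQ^n).$$
If $n=1$, then also $\rho\le1$.

*Proof.* Put $D=Q^n$, $\Lambda=8q^2TD$ and $X=[\Lambda]^{q+1}$. Write points as $x=(\zeta,\xi)$ with $\xi\in\mathbb Z^q$. Let $\partial(x)$ be the $\ell_\infty$ distance from $x$ to $\mathbb Z^{q+1}\setminus X$. On $\mathbb Z^{q+1}$ define
$$w(x)=\min\Big\{1,\ \max\Big\{0,\ \frac{\partial(x)-D}{TD}\Big\}\Big\}.$$
Let $t_u=(1,\alpha(u))$, so $\|t_u\|_\infty\le D$. Set $J_u(x,x+t_u)=w(x)$, with all other entries zero. If $w(x)>0$, then both $x$ and $x+t_u$ lie in $X$.

We have $a_u(x)=w(x)$ and $b_u(x)=w(x-t_u)$, so $|a_u-b_u|\le1/T$. Also, $w=1$ outside a fraction at most $4(q+1)TD/\Lambda\le\eta$ of $X$.

Take $H=\varnothing$, and let $f$ be the centering of
$$\langle\xi,\alpha(v)\rangle-\tfrac12\zeta|\alpha(v)|^2.$$
This expression has absolute value at most $\Lambda D^2$, which bounds $\phi$. On the support of $J_u$,
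$$\Gamma_f=\tfrac12|\alpha(u)-\alpha(v)|^2.$$
For $u\ne v$ this is at least $1$, and it equals $1$ when $n=1$. ∎

### 3.2 Adding a clock

The next lemma is the main step. It divides the imbalance by $r$ at a cost of $O_q(n+\log r)$ bits, where separate counters would cost order $n\log r$.

**Lemma 7.** Suppose a gadget of length $n$ has mass at least $1-2\eta$ and imbalance at most $\delta$. For every integer $r\ge1$ there is a gadget of length $n$, mass at least $1-3\eta$ and imbalance at most $\delta/r$, such that $|a'_u-b'_u|\le1/r$ pointwise and
$$\phi'=\kappa r\phi,\qquad \sigma'\le r(\kappa\sigma+2q^2n^2),\qquad \rho'\le\kappa\rho,\qquad s'\le s+q^2(n+\log r).$$

*Proof.* **States.** Put $\Lambda=2q^2nr$, $P=\Lambda Q^{n-1}$ and
$$X'=X\times\{0,\dots,r-1\}\times\mathbb Z_P^q.$$
Since $\log P\le\log r+qn$, the bound on $s'$ holds.

For $z\in\mathbb Z_P$ and $\ell\in[n]$, let $[z]_\ell\in[0,\Lambda)$ be the real number $z/Q^{n-\ell}$ reduced modulo $\Lambda$. This is well defined because $\Lambda Q^{n-\ell}$ divides $P$. Call $\theta\in\mathbb Z_P^q$ *safe* if
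$$[\theta_c]_\ell<\Lambda-2r\qquad\text{for all }c\in[q],\ \ell\in[n].$$
The unsafe fraction is at most $qn\cdot2r/\Lambda=\eta$.

**Transitions.** Fix $u$. Every state can be written uniquely as
$$\langle x,\zeta,\theta\rangle:=(x,\ \zeta,\ \theta+\zeta\alpha(u)).$$
For $0\le i\le r$ put $w_i=(1-i/r)b_u+(i/r)a_u$. For each safe $\theta$, give $J'_u$ the following entries:

- a *tick* from $\langle x,\zeta,\theta\rangle$ to $\langle x,\zeta+1,\theta\rangle$ of weight $w_{\zeta+1}(x)$, for $0\le\zeta<r-1$;
- a *reset* from $\langle x,r-1,\theta\rangle$ to $\langle y,0,\theta\rangle$ of weight $J_u(x,y)$.

All other entries are zero. For safe $\theta$, the row sum at $\langle x,\zeta,\theta\rangle$ is $w_{\zeta+1}(x)$ and the column sum is $w_\zeta(x)$. Both lie in $[0,1]$, and their difference is $(a_u(x)-b_u(x))/r$. This proves (G1) and both imbalance bounds. Since $\operatorname{avg}a_u=\operatorname{avg}b_u$, the mass is at least $(1-\eta)(1-2\eta)\ge1-3\eta$.

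**Potentials.** Regard each old potential as a function on $X'$ through the first coordinate, and multiply it by $\kappa r$. In particular $f'=\kappa rf$. For each $\ell$, add to $H$ and to $H_\ell$ one new potential $g_\ell$, the centering of
$$\big((x,\zeta,\xi),v\big)\longmapsto\frac1{1-\eta}\Big[\big(\xi-\zeta\alpha_{<\ell}(v)\big)_{v_\ell}\Big]_\ell.\tag{3}$$
Its values lie in an interval of length at most $2\Lambda$, so $\|g_\ell\|\le\Lambda$. This gives the bound on $\sigma'$.

On ticks $W'_u=0$, and on resets $W'_u=\kappa rW_u$. Resets start from only one of the $r$ clock values. Hence $\rho'\le\kappa\rho$.

**Verification of (G2).** Let $v_{<\ell}=u_{<\ell}$. For $c\in[q]$ put
$$t_c=\sum_{j\ge\ell:\ u_j=c}Q^{\ell-j}.$$
Since $\sum_{i\ge1}Q^{-i}=\eta$, we have $t_{u_\ell}\in[1,1+\eta]$, and $t_c\in[0,\eta]$ for $c\ne u_\ell$. In particular $0\le\zeta t_c<2r$. So for safe $\theta$ there is no wraparound modulo $\Lambda$, and the value of (3) at $\langle x,\zeta,\theta\rangle$ is
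$$\frac{[\theta_{v_\ell}]_\ell+\zeta t_{v_\ell}}{1-\eta}.$$
The same formula holds with $u$ in place of $v$.

Put $\gamma=(t_{u_\ell}-t_{v_\ell})/(1-\eta)$. Then $\gamma=0$ if $u_\ell=v_\ell$, and $1\le\gamma\le\kappa$ otherwise. On a tick, the old potentials do not change, so the left side of (2) equals $\gamma$. On a reset, it is at least
$$\kappa r\,\mathbf 1[u_\ell\ne v_\ell]-(r-1)\gamma\ \ge\ \mathbf 1[u_\ell\ne v_\ell].$$
Thus (2) holds in both cases. ∎

### 3.3 Taking a coded power

Let $k\ge1$ be an integer and put $d=q^2k$. There is a code $C:[q]^k\to[q]^d$ whose distinct codewords agree in fewer than $3\eta d$ positions. Indeed, by the Chernoff bound, a random word agrees with a fixed word in at least $3d/q$ positions with probability at most $e^{-d/q}\le q^{-k}$. So the codewords can be chosen greedily.

Take a gadget of length $n$ on $X$. Split $u\in[q]^{nk}$ into consecutive blocks $u^{(1)},\dots,u^{(n)}$ of length $k$. For $i\in[d]$ put
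$$u^{[i]}=\big(C(u^{(1)})_i,\dots,C(u^{(n)})_i\big)\in[q]^n.$$
For each potential $g$ of the gadget, define a potential on $X^d\times[q]^{nk}$ by
$$\bar g(x,v)=\frac1{(1-7\eta)d}\sum_{i=1}^dg(x_i,v^{[i]}).$$
The new main potential is $\bar f$, and the new auxiliary family is $\{\bar h:h\in H\}$. Every position in block $\ell$ is assigned the subfamily $\{\bar h:h\in H_\ell\}$. Define $\bar W_u$ from $\bar f$ as before.

For each $u$, define a random pair $(\mathbf x,\mathbf y)$ in $X^d\times X^d$, independently in each coordinate $i$. Choose $\mathbf x_i$ uniformly. For each $y\in X$, with probability $J_{u^{[i]}}(\mathbf x_i,y)$, coordinate $i$ *moves* and $\mathbf y_i=y$. With the remaining probability it stays, and $\mathbf y_i=\mathbf x_i$. Let $\mathcal E$ be the event that at least $(1-4\eta)d$ coordinates move.

**Lemma 8.** Suppose the gadget has mass at least $1-3\eta$ and imbalance at most $\delta$. Then for every $u$:

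**(a)** $\Pr(\mathcal E^c)\le e^{-2k}$. The point $\mathbf y$ has density
$$\beta(y)=\prod_i\big(1+b_{u^{[i]}}(y_i)-a_{u^{[i]}}(y_i)\big),$$
and $\operatorname{avg}\beta^2\le e^{d\delta^2}$.

**(b)** On $\mathcal E$, the new potentials satisfy (2) at $(\mathbf x,\mathbf y)$, for every position and every $v$ that agrees with $u$ before that position.

**(c)** For every potential $g$ and every $v$,
$$\|\bar g\|\le\frac{\|g\|}{(1-7\eta)\sqrt d},\qquad \mathbb E|\bar g(\mathbf y,v)|\le\frac{(2+\delta\sqrt d)\,\|g\|}{(1-7\eta)\sqrt d}.$$

**(d)** $\mathbb E\,\bar W_u(\mathbf x,\mathbf y)\le\rho/(1-7\eta)$.

*Proof.* (a) Each coordinate moves with probability at least $1-3\eta$. Hoeffding's inequality gives $\Pr(\mathcal E^c)\le e^{-2\eta^2d}=e^{-2k}$. The formula for $\beta$ follows from the definition. Each factor has second moment at most $1+\delta^2$, because $b-a$ has average zero.

(b) Suppose the position lies in block $\ell$. The earlier blocks of $u$ and $v$ agree, so $u^{[i]}_{<\ell}=v^{[i]}_{<\ell}$ for all $i$. Before division by $(1-7\eta)d$, a coordinate that stays contributes $0$ to the left side of (2). By (G2), a coordinate that moves contributes at least $\mathbf 1[u^{[i]}_\ell\ne v^{[i]}_\ell]$. So the total is nonnegative.

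If $u$ and $v$ differ at the given position, then $C(u^{(\ell)})$ and $C(v^{(\ell)})$ differ in at least $(1-3\eta)d$ coordinates. On $\mathcal E$, at least $(1-7\eta)d$ of these move.

(c) The first bound follows from independence and centering. The variables $g(\mathbf y_i,v^{[i]})$ are also independent. Each has mean of absolute value at most $\delta\|g\|$, by Cauchy–Schwarz. Each has variance at most $2\|g\|^2$, because $\mathbf y_i$ has density at most $2$. So their sum has expected absolute value at most $(d\delta+\sqrt{2d})\|g\|$.

(d) The quantity $(1-7\eta)d\,\bar W_u$ is at most the sum of $W_{u^{[i]}}(\mathbf x_i,\mathbf y_i)$ over the coordinates that move. Each coordinate contributes at most $\rho$ in expectation. ∎

### 3.4 One round

**Lemma 9.** Suppose a gadget of length $n$ has mass at least $1-2\eta$ and imbalance at most $\delta\le1$. Let $k\ge q$ be an integer with $e^{-k}\le\delta/k^6$. Then there are a number $\delta'\in[\delta/k^6,\ \delta/k^2]$ and a gadget of length $nk$, mass at least $1-2\eta$ and imbalance at most $\delta'$, with
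$$\sigma'\delta'\le3\sigma\delta+5q^2n^2\delta,\qquad \phi'\delta'\le3\phi\delta,\qquad \rho'\le(1+10\eta)\rho,$$
$$\frac{s'}{nk}\le q^2\Big(\frac sn+q^2\Big(1+\frac{6\log k}{n}\Big)\Big).$$

*Proof.* Apply Lemma 7 with $r=k^6$, and then take the coded power with $d=q^2k$. Call the resulting state set $Y$. Define
$$J'_u(x,y)=(1-\eta)\,|Y|\,\Pr(\mathbf x=x,\ \mathbf y=y,\ \mathcal E),\qquad \delta'=\frac{2\sqrt d\,\delta}{r}.$$
The number $\delta'$ lies in the stated interval. Condition (G2) follows from Lemma 8(b).

Since $d\le\eta r$, we have $\beta\le(1+1/r)^d\le e^\eta\le1/(1-\eta)$. This gives (G1). More precisely, the row and column sums are
$$a'_u=(1-\eta)-z_1,\qquad b'_u=(1-\eta)\beta-z_2,$$
where $z_1,z_2$ take values in $[0,1]$ and have average at most $e^{-2k}$. So the mass is at least $1-2\eta$. By Lemma 8(a),
$$\|a'_u-b'_u\|_2\le\|\beta-1\|_2+2e^{-k}\le\sqrt{2d}\,\frac\delta r+\frac{2\delta}r\le\delta'.$$

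Lemmas 7 and 8 give
$$\sigma'\delta'\le\frac{2\delta(\kappa\sigma+2q^2n^2)}{1-7\eta},\qquad \phi'\delta'\le\frac{2\kappa\phi\delta}{1-7\eta},\qquad \rho'\le\frac{\kappa\rho}{1-7\eta},$$
and $s'\le d\,(s+q^2(n+6\log k))$. The stated bounds follow because $\eta\le1/100$. ∎

## 4. Iteration

Each round can increase the length exponentially while multiplying $s/n$ by only $q^{O(1)}$. The quantity $n^2\delta$ does not increase, so the auxiliary potentials stay under control.

**Proposition 10.** Let $q,n_0,N,m,T$ be positive integers with
$$q\ge100,\qquad m\le\log^*N,\qquad T\ge\max\{n_0,\ q^2m^2\},$$
and let $\lambda\ge1/T$. For $1\le i\le m$ put $k_i=\max\{T,\lceil\log^{(m+1-i)}N\rceil\}$. Put also
$$\tau=\frac{3^{m+2}q^2n_0^2}{T},\qquad \Phi=8\cdot3^{m+1}q^2(q+1)^{3n_0},\qquad \nu=1+\frac{\log k_1}{n_0}.$$
Assume that $N\ge(1+\lambda^2)k_m^{16m}$.

Then there are a set $U$ of $2^N$ users, a set $X$ with $\log|X|\le2Nq^{3m+5}\nu$, and functions $f:X\times U\to\mathbb R$ and $G:X\times U\to[0,\infty)$, with the following property. For each $u\in U$ there are a random pair $(\mathbf x,\mathbf y)\in X^2$ and an event $\mathcal E$ such that:

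**(i)** $\mathbf x$ is uniform, $\mathbf y$ has a density $\beta$ with $\operatorname{avg}\beta^2\le e^{\lambda^2}$, and $\Pr(\mathcal E^c)\le1/T$.

**(ii)** On $\mathcal E$, simultaneously for all $v\ne u$,
$$\Gamma_f(\mathbf x,\mathbf y;u,v)\ge1-G(\mathbf x,u)-G(\mathbf y,u)-G(\mathbf x,v)-G(\mathbf y,v).$$

**(iii)** For every $v\in U$,
$$\mathbb E\,G(\mathbf x,v)\le\tau/\lambda,\qquad \mathbb E\,G(\mathbf y,v)\le(2+\lambda)\tau/\lambda,$$
$$\mathbb E|f(\mathbf x,v)|\le\Phi/\lambda,\qquad \mathbb E|f(\mathbf y,v)|\le(2+\lambda)\Phi/\lambda.$$

**(iv)** If $n_0=1$, then $W=\max_{v\in U}\Gamma_f(\mathbf x,\mathbf y;u,v)$ satisfies $\mathbb EW\le(1+10/q)^{m+1}$.

*Proof.* The definition gives $T\le k_1\le\dots\le k_m$. It also gives $\log k_{i+1}\le k_i$ for $i<m$, and $\log N\le k_m$.

**The $m$ rounds.** Start from Lemma 6 with length $n_0$ and $\delta_0=1/T$. Apply Lemma 9 successively with $k_1,\dots,k_m$. A subscript $i$ denotes the parameters after round $i$. Each application is valid because
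$$\delta_{i-1}/k_i^6\ge k_i^{-7m}\ge e^{-k_i},$$
where we used $\ln k_i\le\sqrt{k_i}$ and $\sqrt{k_i}\ge100m$.

We have $n_i=n_0k_1\cdots k_i$ and $n_i^2\delta_i\le n_0^2/T$. Induction gives
$$\sigma_i\delta_i\le\frac{3^i-1}2\cdot\frac{5q^2n_0^2}T,\qquad \phi_i\delta_i\le3^i\cdot8q^2Q^{3n_0},\qquad \rho_i\le(1+10\eta)^i\rho_0.\tag{4}$$
For the size, $s_0/n_0\le q^2\nu$. Since $\log k_i\le n_{i-1}$ for $i\ge2$, every round satisfies
$$s_i/n_i\le q^2(s_{i-1}/n_{i-1}+7q^2\nu).$$
Therefore $s_i/n_i\le q^{3i+2}\nu$.

**The last step.** Put
$$k=\lceil N/n_m\rceil,\qquad d=q^2k,\qquad r=\lceil\delta_m\sqrt d/\lambda\rceil.$$
We have $n_m\le k_m^{2m}$ and $\delta_m\ge k_m^{-7m}$. So the assumption on $N$ gives $k\ge T$, $N\le n_mk\le2N$ and $\delta_m\sqrt d\ge\lambda$. Since also $\delta_m\le1/T\le\lambda$, we obtain
$$\frac{\delta_m}r\le\frac\lambda{\sqrt d},\qquad r\le\frac{2\delta_m\sqrt d}\lambda\le2q\sqrt N\le N.\tag{5}$$

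Apply Lemma 7 with this $r$, and take the coded power with this $k$. Let $X$ be the resulting state set and $f$ its main potential. Let $G$ be the sum of the absolute values of all its auxiliary potentials. Let $U$ be any $2^N$ words in $[q]^{n_mk}$. Since $\log r\le\log N\le n_m$,
$$\log|X|\le q^2k(s_m+2q^2n_m)\le2Nq^{3m+5}\nu.$$

Statement (i) follows from Lemma 8(a) and (5). Statement (ii) is Lemma 8(b) at the first position where $u$ and $v$ differ. By (4) and (5),
$$\frac{r(\kappa\sigma_m+2q^2n_m^2)}{(1-7\eta)\sqrt d}\le\frac{3\sigma_m\delta_m+5q^2n_0^2/T}\lambda\le\frac\tau\lambda,\qquad \frac{\kappa r\phi_m}{(1-7\eta)\sqrt d}\le\frac\Phi\lambda.$$
So Lemma 8(c) gives (iii). Finally, (iv) follows from Lemma 8(d), Lemma 7, (4) and $\rho_0\le1$. ∎

## 5. The optimal rate

### Proof of Theorem 4

Fix an integer $M\ge\max\{100,\ 28p/\varepsilon\}$. Apply Proposition 10 with
$$N=\lceil\log K\rceil,\quad m=\log^*N,\quad n_0=1,\quad q=20M^2(m+1),\quad T=3^{m+3}q^2M^3,\quad \lambda=1/M.$$
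Its hypotheses hold for large $K$, since $k_m^{16m}=N^{o(1)}$. Here $k_1=T$, so
$$\log|X|\le m^{(3+o(1))m}\log K.\tag{6}$$
Keep any $K$ of the users. For the random pair of any user $u$, and for every $v$,
$$\Pr(\mathcal E^c),\ \ \mathbb E\,G(\mathbf x,v),\ \ \mathbb E\,G(\mathbf y,v)\ \le\ M^{-2},\qquad \mathbb EW\le1+M^{-2}.\tag{7}$$

**The variable $W$ is rarely much larger than $1$.** Apply (ii) with one fixed $v\ne u$. Together with $W\ge0$ and (7), it gives $\mathbb E(1-W)_+\le5M^{-2}$. Hence $\mathbb E(W-1)_+\le6M^{-2}$, and
$$\Pr(W>1+1/M)\le6/M.\tag{8}$$

**Colors.** Let $V_0=X\times\mathbb Z_{pM}$, and define
$$\psi_v(x,z)=f(x,v)+z/M\in\mathbb R/p\mathbb Z.$$
Set $\chi^0_v(x,z)=\lfloor\psi_v(x,z)\rfloor\in\mathbb Z_p$ if $G(x,v)\le1/M$ and $\psi_v(x,z)$ is at distance more than $4/M$ from every integer. Otherwise set $\chi_v^0(x,z)=*$.

**Shifts by one.** Fix $u$. Choose $\mathbf z\in\mathbb Z_{pM}$ uniformly and independently, and put
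$$\mathbf z'=\mathbf z+\big\lfloor M\big(1-f(\mathbf y,u)+f(\mathbf x,u)\big)\big\rfloor.$$
Then $\mathbf z'$ is also uniform and independent of $(\mathbf x,\mathbf y)$. For some $\omega\in[0,1/M)$ and all $v$,
$$\psi_v(\mathbf y,\mathbf z')-\psi_v(\mathbf x,\mathbf z)=1-\omega-\Gamma_f(\mathbf x,\mathbf y;u,v)\pmod p.\tag{9}$$

Call an outcome *good* if $\mathcal E$ holds, $W\le1+1/M$, and neither $\chi^0_u(\mathbf x,\mathbf z)$ nor $\chi^0_u(\mathbf y,\mathbf z')$ is $*$. At each endpoint, the condition on $G$ fails with probability at most $1/M$, and the distance condition fails with probability at most $9/M$. By (7) and (8), an outcome is good with probability at least $1-27/M$.

Consider a good outcome. By (9) with $v=u$, the color $\chi_u^0$ increases by exactly $1$. Now let $v\ne u$ have a non-star color at both endpoints. By (ii) and the bound on $W$,
$$1-4/M\le\Gamma_f(\mathbf x,\mathbf y;u,v)\le1+1/M.$$
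By (9), $\psi_v$ changes by at most $4/M$, so $\chi_v^0$ does not change. Thus every good pair satisfies conclusions 1 and 2 of the theorem with $j=1$.

Form the $V_0\times V_0$ matrix whose entry at a pair is $|V_0|$ times the probability that the outcome is good and equals that pair. Its row sums are at most $1$, and its column sum at $(y,z')$ is at most $\beta(y)$. Divide that column by $\max\{1,\beta(y)\}$. The total loss is at most
$$|V_0|\operatorname{avg}(\beta-1)_+\le\tfrac12|V_0|\sqrt{e^{\lambda^2}-1}\le|V_0|/M.$$
Rounding gives a matching of at least $(1-28/M)|V_0|$ good pairs. Regard it as an injective partial map $\pi_u$ on $V_0$.

**All shifts.** Let $V=V_0^{p-1}$. Let $\chi_v$ be the sum of the colors $\chi_v^0$ of the coordinates, or $*$ if any of them is $*$. For $1\le j\le p-1$, define $\pi_{u,j}$ on $(\operatorname{dom}\pi_u)^{p-1}$ by applying $\pi_u$ to the first $j$ coordinates.

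This domain has density at least $1-28p/M\ge1-\varepsilon$, and conclusions 1 and 2 hold. By (6) and $m\le\log^*K$, we have $p|V|\le K^{L(K)}$ for large $K$. ∎

### Proof of Theorem 1

We use Theorem 4 in place of the full set of $p$-ary sequences, as used in the constructions of [2, 4].

Choose integers $1\le a<p$ with $a/p<\mu$ and $(p-a)/a\le(1-\mu)/\mu+\varepsilon$. Apply Theorem 4 with an error $\varepsilon'$ such that $a/p+3p\varepsilon'\le\mu$.

For each $u$, the largest non-star color class of $\chi_u$ has density at least $(1-\varepsilon')/p$. Applying the injections $\pi_{u,j}$ to it shows that each of the $p$ classes has density at least $1/p-2\varepsilon'$.

Partition $\mathbb Z_p=I\sqcup I'$ with $|I|=a$. Put $\mathcal F=V\times I$ and $\mathcal S=V\times I'$, and let
$$A_u=\{(x,i):\chi_u(x)\in I'\},\qquad B_u=\{(y,i'):\chi_u(y)\in I\}.$$
Let $\mathcal M_u$ consist of the pairs $((x,i),(y,i'))\in\mathcal F\times\mathcal S$ with $\chi_u(x)=i'$ and $y=\pi_{u,i-i'}(x)$.

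For such a pair, $\chi_u(y)=i$. So either endpoint determines the other, and $\mathcal M_u$ is a matching in $A_u\times B_u$. The pair cannot lie in $A_v\times B_v$ for $v\ne u$, because $\chi_v(x)$ and $\chi_v(y)$ would then be different non-star colors. Finally,
$$|\mathcal M_u|\ge a(p-a)(1/p-3\varepsilon')|V|\ge(1-\mu)|\mathcal F|.$$
Lemma 5 gives a PDA of rate at most $(p-a)/a$ with $F=a|V|\le K^{L(K)}$. ∎

### Proof of Theorem 3

Use the preceding construction with $p=2$, $a=1$, $K=\lfloor n^{1/(2L(n))}\rfloor$, and $\varepsilon'$ so small that $1/4-3\varepsilon'/2>c$. By Lemma 5, it gives a bipartite graph on $2|V|\le\sqrt n$ vertices that decomposes into $K$ induced matchings. Each has size at least $(1/2-3\varepsilon')|V|$.

Take $\lfloor n/(2|V|)\rfloor$ disjoint copies, merge corresponding matchings, and add isolated vertices to reach $n$ vertices. For large $n$ each matching has at least $cn$ edges. Delete edges to make every size $\lceil cn\rceil$. ∎

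## 6. Polynomial subpacketization

### Proof of Theorem 2

We stop after a bounded number of rounds and start from a longer seed. Put
$$q=100,\quad m=j+1,\quad N=\lceil\log K\rceil,\quad n_0=\lceil\log^{(m+1)}N\rceil,\quad M=\lceil35/\mu\rceil.$$
Let $T=3^{m+3}q^2n_0^2M$ and $\lambda=M\Phi$, with $\Phi$ as in Proposition 10. Then $\lambda$ is an integer and $\lambda=2^{O(n_0)}$.

Both $\lambda$ and $k_m^{16m}$ are at most polylogarithmic in $N$, so the proposition applies for large $K$. For large $K$ we also have $k_1\le2^{n_0}$, so $\nu\le2$. Hence
$$|X|\le K^{C_j},\qquad C_j=8\cdot100^{3j+8}.$$
Keep any $K$ of the users. Since $\tau=1/(3M)$ and $\lambda\ge1$, part (iii) gives
$$\mathbb E\,G(\mathbf x,u),\ \ \mathbb E\,G(\mathbf y,u),\ \ \mathbb E|f(\mathbf x,u)|\ \le\ 1/M,\qquad \mathbb E|f(\mathbf y,u)|\le3\lambda/M.$$

Put $\Theta=\lceil Me^{\lambda^2}\rceil$, and define
$$\mathcal F=X,\qquad \mathcal S=X\times\{-10\lambda,\dots,10\lambda\}\times[\Theta],$$
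$$A_u=\{x:\ |f(x,u)|\le\tfrac1{10},\ G(x,u)\le\tfrac1{10}\},$$
$$B_u=\{(y,t,i)\in\mathcal S:\ t=\lfloor10f(y,u)\rfloor,\ G(y,u)\le\tfrac1{10}\}.$$

Call an outcome for $u$ *good* if $\mathcal E$ holds and
$$\mathbf x\in A_u,\qquad G(\mathbf y,u)\le\tfrac1{10},\qquad |f(\mathbf y,u)|\le\lambda,\qquad \beta(\mathbf y)\le\Theta.$$
Note that $\mathbb E\beta(\mathbf y)=\operatorname{avg}\beta^2\le e^{\lambda^2}$. By (i) and Markov's inequality, the probability of a bad outcome is at most $(1+20+10+3+1)/M\le\mu$.

For each good pair $(x,y)$ and each $i\in[\Theta]$, give the edge from $x$ to $(y,\lfloor10f(y,u)\rfloor,i)$ the weight
$$\frac{|X|}\Theta\Pr(\text{good},\ \mathbf x=x,\ \mathbf y=y).$$
All row and column sums are at most $1$, and the total is at least $(1-\mu)|X|$. Rounding gives a matching $\mathcal M_u\subseteq A_u\times B_u$ of at least that size.

Suppose an edge $(x,(y,t,i))$ of $\mathcal M_u$ lies in $A_v\times B_v$ for some $v\ne u$. Then $|f(y,u)-f(y,v)|\le1/10$ and $|f(x,u)|,|f(x,v)|\le1/10$. So $\Gamma_f(x,y;u,v)\le3/10$. But (ii) gives $\Gamma_f(x,y;u,v)\ge6/10$. This contradiction proves (1).

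Lemma 5 now gives a PDA with $F=|X|$, memory ratio at most $\mu$, and rate at most
$$(20\lambda+1)\Theta\le2^{2^{O(n_0)}}.$$
Since $n_0=O(\log^{(j+3)}K)=o(\log^{(j+2)}K)$, this rate is at most $\log^{(j)}K$ for large $K$. ∎

## 7. What remains

The exponent in Theorem 1 is unbounded because each of about $\log^*K$ rounds pays for an error-correcting code. Whether a bounded exponent is possible at constant rate remains open. By Theorem 1, a negative answer at any rate above $(1-\mu)/\mu$ would have to detect growth of $\log F/\log K$ that is slower than every fixed iterated logarithm.
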